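# Out(F₃) is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed $\mathrm{Out}(F_3)$ in the extended mapping class group of a sphere with eight marked points, and deduce that it is linear. This settles the last open case of the linearity problem for $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$. The proof lifts $\mathrm{Out}(F_3)$ to the genus three handlebody group. We also give an obstruction to lifting in higher rank: for $n\ge5$, no finite-index subgroup of the mapping class group of $\#_n(S^2\times S^1)$ is realized by homeomorphisms.

## 1. Introduction

Maps are composed from right to left, and $\mathrm{Mod}^\pm$ allows orientation-reversing classes. A group is *linear* if it embeds in some $\mathrm{GL}_N(\mathbb C)$.

### Previous results

**Linearity.** Formanek and Procesi [FP] proved that $\mathrm{Aut}(F_n)$ is not linear for $n\ge3$. Hence $\mathrm{Out}(F_n)$ is not linear for $n\geq4$. On the other hand, $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$, and $\mathrm{Aut}(F_2)$ is linear by Dyer–Formanek–Grossman [DFG] and Krammer [Kr1].

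This leaves $\mathrm{Out}(F_3)$, whose linearity is Question 15 of Bridson and Vogtmann [BV]. To my knowledge the question has remained open. McCool [Mc] found a faithful polynomial action of this group. Kielak [Ki] showed that its complex representations of dimension at most six factor through $\mathrm{GL}_3(\mathbb Z)$. By Brendle and Hamidi-Tehrani [BH], the groups $\mathrm{Aut}(F_n)$ for $n\ge3$ and $\mathrm{Out}(F_n)$ for $n\ge4$ embed in no surface mapping class group.

**Lifting.** Let $M_n=\#_n(S^2\times S^1)$. Brendle, Broaddus and Putman [BBP] proved that $\mathrm{Mod}(M_n)\to\mathrm{Out}(F_n)$ splits, so that
$$\mathrm{Mod}(M_n)\cong(\mathbb Z/2)^n\rtimes\mathrm{Out}(F_n).$$
There are two natural ways to ask for a stronger lift.

First, $M_n$ is the double of the genus $n$ handlebody $V_n$. Let $\mathcal H_n\le \mathrm{Mod}^\pm(\partial V_n)$ consist of the classes that extend over $V_n$. Does the action on $\pi_1V_n$,
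$$\rho:\mathcal H_n\to\mathrm{Out}(F_n),$$
have a section? For $n\geq4$ it does not, even virtually; to my knowledge this is due to Hensel (see [He]).

Second, can mapping classes be realized by a group of homeomorphisms of $M_n$? Chen and Tshishiku [CT] showed that noncyclic groups of sphere twists cannot, so the whole group $\mathrm{Mod}(M_n)$ does not lift for $n\geq2$. That obstruction uses torsion, and does not apply to torsion-free subgroups of finite index.

### New results

**Theorem A.** *The group $\mathrm{Out}(F_3)$ embeds in the extended mapping class group of the sphere with eight marked points. It has a faithful representation in $\mathrm{GL}_{336}(\mathbb C)$.*

Thus $\mathrm{Out}(F_n)$ is linear if and only if $n\le3$. The same holds for $\mathrm{Mod}(M_n)$, which contains $\mathrm{Out}(F_n)$ with finite index by [BBP].

The embedding is explicit. The marked points are the vertices of a cube, and each Nielsen automorphism goes to a pair of opposite half twists on one face. Injectivity comes from the following splitting theorem.

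**Theorem B.** *The map $\rho:\mathcal H_3\to\mathrm{Out}(F_3)$ has a section whose image commutes with a hyperelliptic involution of $\partial V_3$.*

In higher rank we prove a three-dimensional analogue of the non-lifting theorems of Morita and Marković for surfaces.

**Theorem C.** *Let $n\ge5$ and let $\Gamma\le\mathrm{Out}(F_n)$ have finite index. There is no fibre bundle over $K(\Gamma,1)$ with fibre $M_n$ whose monodromy $\Gamma\to\mathrm{Out}(F_n)$ is the inclusion. In particular, no finite-index subgroup of $\mathrm{Out}(F_n)$ or of $\mathrm{Mod}(M_n)$ lifts to $\mathrm{Homeo}(M_n)$.*

Sections 2–4 prove Theorems A and B. Section 5, which is independent of them, proves Theorem C and recovers the failure of Theorem B for $n\ge4$. I do not decide virtual realization by homeomorphisms of $M_n$ for $n=3,4$.

## 2. From free group automorphisms to braids on a cube

### Gersten's presentation

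Identify the six letters $x_i^{\pm1}$ of $F_3$ with the vectors $\pm e_i\in\mathbb R^3$, so that $-a$ is the letter $a^{-1}$. Let $W$ be the group of signed permutation matrices. It acts on $\mathbb R^3$, and it acts on $F_3$ by permuting the letters.

For letters $a\perp b$, let $E_{a,b}$ be the automorphism that sends $a$ to $ab$ and fixes the letters other than $\pm a$. Let $w_{a,b}\in W$ be the rotation with $a\mapsto -b$ and $b\mapsto a$.

**Theorem (Gersten [Ge, Theorem 1.2]; see also [BS, Appendix A]).** *The group $\mathrm{Aut}(F_3)$ is generated by $W$ and the $E_{a,b}$. The relations of $W$, together with the following, are defining relations.*

- **(G1)** $E_{a,-b}=E_{a,b}^{-1}$.
- **(G2)** $E_{a,b}$ and $E_{c,d}$ commute if $a\notin\{c,d,-d\}$ and $b\notin\{c,-c\}$.
- **(G3)** $E_{b,c}^{-1}E_{a,b}^{-1}E_{b,c}E_{a,b}=E_{a,c}$ if $a,b,c$ are mutually orthogonal.
- **(G4)** $E_{-b,-a}E_{-a,b}E_{b,a}=w_{a,b}$.
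- **(G5)** $gE_{a,b}g^{-1}=E_{ga,gb}$ for $g\in W$.

Gersten composes from left to right, so his words appear reversed here.

### Half twists

Let $S$ be the boundary of the cube $[-1,1]^3$, and let $P$ be its set of eight vertices. The group $W$ acts on $(S,P)$. For a letter $a$, *face $a$* is $\{x\in S:x\cdot a=1\}$.

For $a\perp b$, let
$$h(a,b)=h(b,a)\in\mathrm{Mod}(S,P)$$
be the half twist about the common edge of faces $a$ and $b$, taken counterclockwise as seen from outside. This edge is parallel to $a\times b$.

Half twists about disjoint edges commute. In particular this applies to parallel edges, and to edges of opposite faces. Also
$$g\,h(a,b)\,g^{-1}=h(ga,gb)^{\det g}\qquad(g\in W).\tag{1}$$

Identify $S$ radially with a round sphere. Let $\delta_a$ be the mapping class that rotates a cap containing face $a$ counterclockwise through $\pi/2$, with the angle of rotation decreasing to zero before the equator.

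**Lemma 1.** *For all letters $v\perp a$,*
$$\delta_a=h(a,v)\,h(a,a\times v)\,h(a,-v).$$

*Proof.* This is the familiar description of $\sigma_1\sigma_2\sigma_3\in B_4$ as a rotation. We include the argument to fix the handedness.

Work in the braid group of a disc around face $a$. Number the sides of the face counterclockwise, starting with the side shared with face $v$, and let $s_1,\dots,s_4$ be their half twists. The claim is that $\delta_a=s_1s_2s_3$.

A counterclockwise half twist about a side drags the terminal endpoint of that side through the interior of the square. So $s_2$ carries side 3 to a diagonal, and $s_1$ carries that diagonal to side 4. Thus $s_1s_2s_3$ conjugates $s_3$ to $s_4$. By the braid relations, it also conjugates $s_1$ to $s_2$ and $s_2$ to $s_3$.

The rotation $\delta_a$ does the same, so the two elements differ by a central element, that is, by a power of the full twist. The full twist is $\delta_a^4$ and has exponent sum 12. Hence both elements have exponent sum 3, and they are equal. ∎

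### The homomorphism

For $a\perp b$, define
$$\boxed{\ \varepsilon_{a,b}=h(a,\,a\times b)\;h(a,\,-a\times b)^{-1}.\ }$$
The two edges involved are the sides of face $a$ parallel to $b$.

**Proposition 2.** *There is a homomorphism $\Phi:\mathrm{Out}(F_3)\to\mathrm{Mod}^\pm(S,P)$ that sends $E_{a,b}$ to $\varepsilon_{a,b}$ and sends each $g\in W$ to the corresponding symmetry of the cube.*

*Proof.* We check Gersten's relations, and then the inner automorphisms.

**(G1).** Replacing $b$ by $-b$ interchanges the two commuting half twists.

**(G5).** This follows from (1) and the identity $ga\times gb=(\det g)\,g(a\times b)$.

**(G2).** If $c=-a$, the two elements involve edges of opposite faces. Otherwise $c\perp a$, and both $b$ and $d$ are orthogonal to $a$ and $c$. Then $d=\pm b$, so all the edges involved are parallel. In either case the elements commute.

**(G3).** The half twists about the sides of face $a$, in counterclockwise order, are
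$$s_1=h(a,a\times b),\quad s_2=h(a,-b),\quad s_3=h(a,-a\times b),\quad s_4=h(a,b).$$
Lemma 1 gives $s_1s_2s_3=s_3s_4s_1$. Since $\varepsilon_{a,b}=s_1s_3^{-1}$ and $s_1$ commutes with $s_3$, this says
$$\varepsilon_{a,b}^{-1}\,h(a,b)\,\varepsilon_{a,b}=h(a,-b).\tag{2}$$
Moreover, $\varepsilon_{a,b}$ commutes with $h(-a,b)$, whose edge lies on the opposite face.

Let $\eta=\det(a,b,c)=\pm1$. Then $b\times c=\eta a$ and $a\times c=-\eta b$, so
$$\varepsilon_{b,c}=\big(h(a,b)\,h(-a,b)^{-1}\big)^{\eta},\qquad \varepsilon_{a,c}=\big(h(a,-b)\,h(a,b)^{-1}\big)^{\eta}.$$
All the half twists in this display commute, since their edges are parallel to $c$. By (2),
$$\varepsilon_{b,c}^{-1}\big(\varepsilon_{a,b}^{-1}\varepsilon_{b,c}\varepsilon_{a,b}\big)
=\big(h(a,b)\,h(-a,b)^{-1}\big)^{-\eta}\big(h(a,-b)\,h(-a,b)^{-1}\big)^{\eta}=\varepsilon_{a,c}.$$

**(G4).** Put $c=a\times b$. Each of $(-b)\times(-a)$, $(-a)\times b$ and $b\times a$ equals $-c$. Collecting the half twists on the opposite faces $-c$ and $c$ gives
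$$\varepsilon_{-b,-a}\,\varepsilon_{-a,b}\,\varepsilon_{b,a}
=\big[h(-c,-b)\,h(-c,-a)\,h(-c,b)\big]\,\big[h(c,b)\,h(c,-a)\,h(c,-b)\big]^{-1}.$$
Since $c\times b=-a$, Lemma 1 identifies this with $\delta_{-c}\,\delta_c^{-1}$.

That map rotates each circle of latitude about the oriented axis $c$. The angle is $-\pi/2$ on both caps, and it varies continuously on the band between them. The band contains no marked points, so we may deform the angle linearly to the constant $-\pi/2$. The result is the rigid rotation $a\mapsto-b$, $b\mapsto a$, which is $w_{a,b}$.

**Inner automorphisms.** The automorphism $x\mapsto b^{-1}xb$ is the product of the four $E_{a,b}$ with $a\perp b$. Its image is
$$\prod_{a\perp b}h(a,a\times b)\,h(a,-a\times b)^{-1},$$
and all these half twists commute. If $a'=a\times b$, then $-a'\times b=a$, so $h(a,a\times b)=h(a',-a'\times b)$. The factors therefore cancel in pairs. ∎

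## 3. The handlebody splitting

We lift $\Phi$ to the double cover of $S$ branched over $P$. We realize this cover as the standard genus three Heegaard surface of the 3-torus, a cubical version of Schwarz's P-surface. The symmetries of this Heegaard splitting were studied by Johnson [Jo].

### The surface

Write $\mathbb R/4\mathbb Z=I\cup J$, where $I=[-1,1]$ and $J=[1,3]$. In $T^3=(\mathbb R/4\mathbb Z)^3$, let
$$V=\{x:\text{at least two coordinates of }x\text{ lie in }I\}.$$
This is a regular neighbourhood of the three coordinate circles through $0$, so it is a genus three handlebody.

Identify $\pi_1(V,0)$ with $F_3$ by letting the letter $a$ be the loop $t\mapsto -ta$, $0\le t\le4$. The linear action of $W$ on $T^3$ preserves $V$ and induces the given action of $W$ on $F_3$.

The surface $\Sigma=\partial V$ is the union of the twelve squares
$$\{x_i=\pm1,\ x_j\in I,\ x_k\in J\},\qquad\{i,j,k\}=\{1,2,3\}.$$
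The involution $\iota(x)=(2,2,2)-x$ interchanges $I$ and $J$ in each coordinate. It preserves $\Sigma$, and its fixed set is $\{\pm1\}^3$.

Fold $\mathbb R/4\mathbb Z$ onto $I$ by $t\mapsto t$ on $I$ and $t\mapsto2-t$ on $J$. Folding all three coordinates gives a $W$-equivariant map $f:\Sigma\to S$. It maps each square homeomorphically onto a face, and its fibres are the orbits of $\iota$. Thus $f$ is the double cover branched over $P$, and $\iota|_\Sigma$ is a hyperelliptic involution.

Regard $\mathcal H_3$ as the subgroup of $\mathrm{Mod}^\pm(\Sigma)$ consisting of classes that extend over $V$.

**Lemma 3.** $\iota\notin\mathcal H_3$.

*Proof.* The curve $\{2\}\times\partial(I\times I)$ bounds a disc in $V$. Its image under $\iota$ is $\{0\}\times\partial(J\times J)$. This is the boundary of the one-holed torus $V\cap\{x_1=0\}$. It represents a commutator of two basis elements of $\pi_1V$, so it is not null-homotopic in $V$. ∎

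Every homeomorphism of $(S,P)$ has two lifts to $\Sigma$. They commute with $\iota$ and differ by $\iota$, and isotopies lift too. Let $Z$ be the centralizer of $\iota$ in $\mathrm{Mod}^\pm(\Sigma)$. We obtain a homomorphism
$$\lambda:\mathrm{Mod}^\pm(S,P)\to Z/\langle\iota\rangle.$$
A half twist about an arc lifts to the Dehn twist, of the same handedness, about the preimage of that arc [FM, §9.4].

**Lemma 4.** *One lift of $\varepsilon_{a,b}$ extends over $V$ and induces $E_{a,b}$ or $E_{a,b}^{-1}$ on $\pi_1V$.*

*Proof.* Put $c=a\times b$, and use the coordinates $u=x\cdot a$ and $v=x\cdot c$. The two edges that define $\varepsilon_{a,b}$ have as preimages the circles
$$\gamma_\pm=\{u=1,\ v=\pm1\},$$
which run in the direction of $b$. So $\varepsilon_{a,b}$ lifts to a product of Dehn twists of opposite handedness about $\gamma_+$ and $\gamma_-$.

In the square $|u|,|v|\le1$, take the polygonal arc from $(1,1)$ through $(\tfrac12,0)$ to $(1,-1)$. Its product with the circle in direction $b$ is a properly embedded annulus $A\subset V$ with boundary $\gamma_+\cup\gamma_-$.

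The twist along $A$ is supported in a neighbourhood $A\times[0,1]=S^1\times[0,1]\times[0,1]$, where it is given by
$$(\theta,s,t)\mapsto(\theta\pm2\pi t,s,t).$$
It restricts on $\Sigma$ to opposite Dehn twists about $\gamma_+$ and $\gamma_-$. For one choice of sign it therefore extends our lift.

The loops $b$ and $c$ miss $A$. The loop $a$ crosses $A$ once, at the point $\frac12a$ on its final segment. The twist inserts there a circle parallel to $b$, which can be slid along that segment to the basepoint. So the induced automorphism fixes $b$ and $c$, and sends $a$ to $ab^{\pm1}$. ∎

### Proof of Theorem B

By Lemma 3, the group $\mathcal H_3\cap Z$ injects into $Z/\langle\iota\rangle$. Its image contains $\lambda\Phi(W)$, because $W$ acts on $V$ and $f$ is equivariant. By Lemma 4, it also contains every $\lambda\Phi(E_{a,b})$. Hence $\lambda\Phi$ lifts uniquely to a homomorphism
$$s:\mathrm{Out}(F_3)\to\mathcal H_3\cap Z.$$

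The endomorphism $\rho s$ of $\mathrm{Out}(F_3)$ is the identity on $W$, and it sends each $E_{a,b}$ to $E_{a,b}^{\pm1}$. The sign is independent of $(a,b)$, by (G5) and the transitivity of $W$ on ordered pairs of orthogonal letters.

Suppose the sign were negative. Applying $\rho s$ to (G4) would give
$$E_{-b,a}\,E_{-a,-b}\,E_{b,-a}=w_{a,b}\quad\text{in }\mathrm{Out}(F_3).$$
On the abelianization, the three factors on the left act successively by
$$b\mapsto b-a\mapsto-a\mapsto-a,$$
whereas $w_{a,b}(b)=a$. So the sign is positive, and $\rho s=\mathrm{id}$. ∎

## 4. Proof of Theorem A

If $\Phi(\varphi)=1$, then $s(\varphi)=1$ by the construction of $s$, and so $\varphi=\rho s(\varphi)=1$. Thus $\Phi$ is injective.

Mapping class groups of punctured spheres are linear by Bigelow–Budney [BB] and Korkmaz [Ko]. We recall their argument to obtain the dimension.

The orientation-preserving classes that fix a given vertex form a subgroup of index 16 in $\mathrm{Mod}^\pm(S,P)$. This subgroup is the braid group $B_7$ modulo its centre, and the centre is generated by the full twist [FM, §9.2].

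By Bigelow [Bi] and Krammer [Kr2], the Lawrence–Krammer representation $B_7\to\mathrm{GL}_{21}(\mathbb C)$ is faithful when its two parameters are algebraically independent. The full twist acts by a scalar [BB]. Its exponent sum is nonzero, so we can multiply the representation by a character of $B_7$ to make it act trivially.

An element in the kernel of the new representation acts by a scalar in the original one, and is therefore central. So we have a faithful 21-dimensional representation of $B_7$ modulo its centre. Inducing it to $\mathrm{Mod}^\pm(S,P)$ gives a faithful representation of dimension $16\cdot21=336$. Composing with $\Phi$ proves the theorem. ∎

**Corollary 5.** *A finite-index subgroup of $\mathrm{Out}(F_3)$ embeds in the pure braid group $P_7$. The group $\mathrm{Out}(F_3)$ has finite asymptotic dimension.*

*Proof.* The pure mapping class group of $(S,P)$ has finite index in $\mathrm{Mod}^\pm(S,P)$, and it is a direct factor of $P_7$ [FM, §9.3]. Mapping class groups of surfaces have finite asymptotic dimension [BBF], and this property passes to subgroups and finite extensions. ∎

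## 5. The obstruction in higher rank

The notation of this section is independent of that of §§2–4. The use of a Borsuk–Ulam obstruction at large scale is in the spirit of Bestvina–Kapovich–Kleiner [BKK].

Fix $d\ge2$. Let $F=F_n$ act on $S^d$ as a classical Schottky group. A fundamental domain $D$ is the complement of $2n$ open round balls with disjoint closures. Put $\Omega=\bigcup_{g\in F}gD$. Then
$$\Omega/F=\#_n(S^{d-1}\times S^1),$$
which is $\partial V_n$ for $d=2$ and $M_n$ for $d=3$. Translates $gD$ and $g'D$ meet exactly when the word distance $d_F(g,g')$ is at most 1.

Let $\mathcal N$ be the normalizer of $F$ in $\mathrm{Homeo}(\Omega)$, with the compact-open topology. Each $h\in\mathcal N$ induces $h_*\in\mathrm{Aut}(F)$ by $hg=h_*(g)h$. Every automorphism arises in this way, since Nielsen's generators are realized by sliding, permuting and flipping handles. The group $\mathcal N/F$ consists of the homeomorphisms of $\Omega/F$ that lift to $\Omega$. For $d\geq3$ it is the full homeomorphism group.

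**Theorem 6.** *Let $n\ge d+2$ and let $\Gamma\le\mathrm{Out}(F)$ have finite index. No bundle over $K(\Gamma,1)$ with fibre $\Omega/F$ and structure group $\mathcal N/F$ has the inclusion $\Gamma\to\mathrm{Out}(F)$ as its monodromy.*

The case $d=3$ gives Theorem C. Indeed, a lift of $\Gamma$ to $\mathrm{Homeo}(M_n)$ would produce the bundle $E\Gamma\times_\Gamma M_n$. A finite-index subgroup of $\mathrm{Mod}(M_n)$ meets the copy of $\mathrm{Out}(F_n)$ from [BBP] in such a subgroup $\Gamma$.

The case $d=2$ shows that $\rho$ has no virtual section for $n\ge4$. This is because every homomorphism to $\mathrm{Mod}^\pm(\partial V_n)$ is the monodromy of a surface bundle [EE].

### 5.1. A sphere of trees

Put $m=d+1$. Give $O=\mathbb R\times[0,\infty)^m$ the $\ell^1$ metric, and let $e_0,\dots,e_m$ be the coordinate vectors.

For $k\le m$, let $\mathcal B_k$ be the space of tuples $p=(p_1,\dots,p_k)$ with $p_j\in T_{j-1}(p)$, where
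$$T_0(p)=\mathbb Re_0,\qquad T_j(p)=T_{j-1}(p)\cup\big(p_j+[0,\infty)e_j\big).$$
Thus $T_k(p)$ is a tree, obtained from a line by attaching $k$ rays in succession.

For $x\in O$, let $\mathrm{ray}(x)$ be the following unit-speed path from $x$. Decrease $x_m$ to zero, then $x_{m-1}$, and so on, and finally decrease $x_0$ to $-\infty$. This path depends continuously on $x$, and it stays in any tree $T_k(p)$ containing $x$.

Call $x,y$ *$R$-divergent* if each has distance at least $R$ from the ray of the other.

**Lemma 7.** *For every $R>0$ there are continuous maps $p:S^d\to\mathcal B_m$ and $x:S^d\to O$ such that, for all $z$, we have $x(z)\in T_m(p(z))$ and $p(-z)=p(z)$, and the points $x(z),x(-z)$ are $R$-divergent.*

*Proof.* Let $X_k$ be the space of triples $(p,x,y)$, where $p\in\mathcal B_k$ and $x,y\in T_k(p)$ are $R$-divergent. It has an involution exchanging $x$ and $y$. We construct equivariant maps $S^{k-1}\to X_k$ by induction, the case $k=m$ being the lemma. For $k=1$, use the point $(0,Re_0,Re_1)$.

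Suppose $z\mapsto(p,x,y)$ is an equivariant map $S^{k-1}\to X_k$. By compactness, choose $L$ so that $x_0,y_0\ge-L$ for all $z$. Put $q=-(L+R)e_0$. Setting $p_{k+1}=q$ gives an equivariant map to $X_{k+1}$. We deform it, not equivariantly, in five steps.

1. Slide $p_{k+1}$ along $\mathrm{ray}(x)$ from $q$ to $x$.
2. Move the first point of the pair from $x$ to $x+Re_{k+1}$.
3. Slide $p_{k+1}$ back to $q$, keeping the first point at $p_{k+1}+Re_{k+1}$.
4. Slide the second point along its ray to $-Le_0$.
5. Scale $p_1,\dots,p_k$ to zero.

Steps 1 and 2 clearly preserve divergence. After step 2, coordinate $k+1$ keeps the first point at distance at least $R$ from the ray of the second. In step 3, the distance from $y$ to the ray of the first point is at least its distance to the original $\mathrm{ray}(x)$. In steps 4 and 5, coordinate $0$ keeps the second point at distance at least $R$ from the ray of the first.

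The final map is constant. Use this null-homotopy on one hemisphere of $S^k$, and extend to the other hemisphere by equivariance. ∎

### 5.2. From trees to automorphisms

Since $n\ge m+1$, we may choose distinct basis elements $c,a_1,\dots,a_m$ of $F$. Let $U\le\mathrm{Aut}(F)$ be the group of automorphisms of the form
$$a_j\mapsto u_ja_j,\qquad u_j\in\langle c,a_1,\dots,a_{j-1}\rangle,$$
that fix $c$ and all remaining basis elements.

For $x\in O$ and $p\in\mathcal B_m$, define $w(x)\in F$ and $\varphi_p\in U$ by
$$w(x)=c^{\lfloor x_0\rfloor}\prod_{j\geq1,\ x_j>0}a_jc^{\lfloor x_j\rfloor},\qquad \varphi_p(a_j)=w(p_j)\,a_j.$$
The product is taken in increasing order of $j$.

The words $w(x)$ are reduced, and every prefix of such a word has the same form. Deleting the last letter changes the vector $(\lfloor x_j\rfloor)_j$ by at most one. Hence
$$d_F(w(x),w(y))\ge|x-y|-(m+1).\tag{3}$$

**Lemma 8.** *There are finite sets $\mathcal S\subset U$ and $Q\subset F$ with the following property. Suppose $|p_j-p'_j|\le1$ for all $j$, and put $\sigma=\varphi_{p'}\varphi_p^{-1}$. Then $\sigma\in\mathcal S$, and*
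$$e(x,x'):=w(x')^{-1}\sigma(w(x))\in Q$$
*whenever $x\in T_m(p)$, $x'\in T_m(p')$ and $|x-x'|\le1$.*

*Proof.* We show by induction on $j$ that there are only finitely many possibilities for $\sigma(a_1),\dots,\sigma(a_j)$, and for $e(x,x')$ with $x\in T_j(p)$ and $x'\in T_j(p')$. For $j=0$, we have $e(x,x')\in\{1,c^{\pm1}\}$.

Let $j\geq1$. The identity $\sigma(w(p_j)a_j)=w(p_j')a_j$ gives
$$\sigma(a_j)=e(p_j,p'_j)^{-1}a_j,$$
which has finitely many possible values by induction.

If $x_j$ and $x'_j$ are both positive, the same identity gives $e(x,x')=c^{\lfloor x_j\rfloor-\lfloor x'_j\rfloor}\in\{1,c^{\pm1}\}$.

Otherwise $x_j,x_j'\le1$. Setting these coordinates to zero gives points $\bar x\in T_{j-1}(p)$ and $\bar x'\in T_{j-1}(p')$ at distance at most 1. Then
$$e(x,x')=v'^{-1}\,e(\bar x,\bar x')\,\sigma(v)\qquad\text{for some }v,v'\in\{1,a_j,a_jc\},$$
and again there are finitely many possibilities. ∎

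### 5.3. Proof of Theorem 6

Suppose the bundle exists. We will construct a continuous map $S^d\to\mathbb R^d$ that identifies no antipodal pair, contradicting the Borsuk–Ulam theorem.

**Hulls.** Place the repelling fixed point of $c$ at infinity. Then $\Omega\subset\mathbb R^d$, and $c^{-k}o\to\infty$ as $k\to\infty$ for every $o\in\Omega$.

The *hull* of a compact subset of $\mathbb R^d$ is its union with its bounded complementary components. Taking hulls preserves inclusions.

The compact sets $A_N=\bigcup_{|g|\le N}gD$ exhaust $\Omega$. Each is connected and is bounded by finitely many round spheres. By the generalized Schoenflies theorem, the hull of $h^{-1}(A_N)$ is a closed ball for every $h\in\mathcal N$.

**The cocycle.** Let $\Gamma_0\le U$ be the preimage of $\Gamma$, which has finite index in $U$. Let $E$ be the standard contractible free $\Gamma_0$-complex, whose simplices are the ordered tuples of elements of $\Gamma_0$.

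Pull the bundle back to $E/\Gamma_0$ and then to $E$, where it becomes trivial. The deck action gives elements $\alpha(\gamma,b)\in\mathcal N/F$, continuous in $b\in E$, such that
$$\alpha(\gamma'\gamma,b)=\alpha(\gamma',\gamma b)\,\alpha(\gamma,b).\tag{4}$$
By the hypothesis on the monodromy, we may take $\alpha(\gamma,b)$ to induce the outer class of $\gamma$. Since $F$ has trivial centre, it has a unique lift to $\mathcal N$ that induces $\gamma$ itself. From now on $\alpha$ denotes this lift. It is continuous in $b$, and it satisfies (4) by uniqueness.

**Constants.** Choose a finite set $\mathcal R\subset\mathcal N$ such that each element of $U$ has the form $r_*\gamma$ with $r\in\mathcal R$ and $\gamma\in\Gamma_0$. The set
$$\Theta=\{\gamma\in\Gamma_0:\ r'_*\gamma r_*^{-1}\in\mathcal S\text{ for some }r,r'\in\mathcal R\}$$
is finite. Let $E_0\subset E$ be the finite subcomplex of simplices of dimension at most $d$ with vertices in $\Theta$. Then
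$$K=\{q\,r'\alpha(\gamma,b)r^{-1}:\ q\in Q,\ r,r'\in\mathcal R,\ \gamma\in\Theta,\ b\in E_0\}$$
is a compact subset of $\mathcal N$.

Choose integers $N_0<\dots<N_d$, with $N_0$ at least the length of every element of $Q$, such that
$$K\cdot A_{N_i}\subset\operatorname{int}A_{N_{i+1}}\qquad(0\le i<d).\tag{5}$$
Now apply Lemma 7 with $R=2N_d+m+3$.

**Charts.** Triangulate $\mathbb{RP}^d$, order its vertices, and lift the triangulation to $S^d$. Take it fine enough that $x$ and each $p_j$ vary by at most 1 on each simplex.

For each vertex $v$, write $\varphi_{p(v)}=(r_v)_*\gamma_v$, making the same choice for $v$ and $-v$. Let $\beta:S^d\to E$ be the simplicial map with $\beta(v)=\gamma_v^{-1}$. It satisfies $\beta(-z)=\beta(z)$. Put
$$h_v(z)=r_v\,\alpha(\gamma_v,\beta(z)),\qquad k_v(z)=w(x(v))^{-1}h_v(z).$$
Then $h_v(z)_*=\varphi_{p(v)}$ and $h_{-v}(-z)=h_v(z)$.

Suppose $v,v',z$ lie in one simplex. By (4),
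$$k_{v'}(z)k_v(z)^{-1}=e\big(x(v),x(v')\big)\;r_{v'}\,\alpha\big(\gamma_{v'}\gamma_v^{-1},\,\gamma_v\beta(z)\big)\,r_v^{-1}.$$
By Lemma 8, the first factor lies in $Q$, and we have $\gamma_{v'}\gamma_v^{-1}\in\Theta$ and $\gamma_v\beta(z)\in E_0$. So this element lies in $K$.

By (5) and compactness, there is therefore an $\epsilon>0$ such that
$$k_v(z)^{-1}A_{N_i}\subset k_{v'}(z')^{-1}A_{N_{i+1}}\tag{6}$$
whenever $v,v',z,z'$ lie in one simplex and $|z-z'|<\epsilon$.

**The map.** Subdivide the triangulation, symmetrically under the antipodal map, to mesh less than $\epsilon$. For each new simplex $\tau$, let $z_\tau$ be its barycentre. Choose a vertex $v_\tau$ of the smallest original simplex containing $\tau$, in such a way that $v_{-\tau}=-v_\tau$. Define
$$C(\tau)=\text{the hull of }\ k_{v_\tau}(z_\tau)^{-1}A_{N_{\dim\tau}}.$$
Each $C(\tau)$ is a ball. By (6), $C(\tau')\subset C(\tau)$ whenever $\tau'$ is a face of $\tau$. Induction over skeleta now gives a continuous map $G:S^d\to\mathbb R^d$ with $G(\tau)\subset C(\tau)$ for every $\tau$.

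**Antipodal balls are disjoint.** Fix $\tau$, and abbreviate
$$A=A_{N_{\dim\tau}},\qquad h=h_{v_\tau}(z_\tau),\qquad x=x(v_\tau),\qquad y=x(-v_\tau).$$
The balls $C(\tau)$ and $C(-\tau)$ are the hulls of $Y_+=h^{-1}(w(x)A)$ and $Y_-=h^{-1}(w(y)A)$ respectively.

Apply $w$ to the points at distances $0,1,2,\dots$ along $\mathrm{ray}(y)$. This gives elements $g_0=w(y),g_1,g_2,\dots$ of $F$, which are eventually successive negative powers of $c$.

Lemma 8 with $p'=p$ gives $d_F(g_i,g_{i+1})\le N_0$, so $\bigcup_ig_iA$ is connected. Divergence and (3) give $d_F(g_i,w(x))\ge2N_d+2$, so this union misses $w(x)A$. Its image under $h^{-1}$ is unbounded, because $h_*\in U$ and so $h$ commutes with $c$.

Hence $Y_-$ lies in the unbounded component of $\mathbb R^d\setminus Y_+$. By symmetry, $Y_+$ lies in the unbounded component of $\mathbb R^d\setminus Y_-$. The connected set $C(\tau)$ misses $Y_-$ and contains $Y_+$, so it too lies in the unbounded component of $\mathbb R^d\setminus Y_-$. That is, $C(\tau)\cap C(-\tau)=\emptyset$.

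Thus $G(z)\ne G(-z)$ for every $z\in S^d$, contradicting the Borsuk–Ulam theorem. ∎
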